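\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathsf X}
\newcommand{\Y}{\mathsf Y}
\newcommand{\di}{\mathsf d}
\newcommand{\m}{\mathfrak m}
\newcommand{\cd}{\mathsf{CD}}
\newcommand{\MCP}{\mathsf{MCP}}
\newcommand{\Leb}{\mathscr L}
\newcommand{\de}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
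\numberwithin{equation}{section}

\title{\textbf{Rectifiability of $\cd(K,N)$ spaces in low dimension}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It is an open problem whether every $\cd(K,N)$ metric measure space is rectifiable. We prove that this is the case for $N\le3$, and that for $N\le 4$ almost every point has a normed space among its tangents. No assumption is made on the infinitesimal norms, on branching, on the reference measure or on uniqueness of tangents. For arbitrary $N$, we show that if the measure has positive and finite $s$-densities with $s<4$, then $s$ is an integer and the space is $s$-rectifiable. The proofs rely on a gap theorem valid in every dimension: on the unrectifiable part, the order of volume growth exceeds the dimension of the Cheeger cotangent space by more than one.
\end{abstract}

\section{Introduction}

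A lower bound on the Ricci curvature constrains the infinitesimal geometry of a space, even when the space is singular. Cheeger and Colding \cite{CC} proved that limits of Riemannian manifolds with such a bound, and with bounded dimension, are rectifiable. The curvature-dimension condition $\cd(K,N)$ of Sturm \cite{Stu} and Lott--Villani \cite{LV} expresses these bounds for a metric measure space $(\X,\di,\m)$ through the convexity of an entropy. For infinitesimally Hilbertian $\cd(K,N)$ spaces, Gigli, Mondino and Rajala \cite{GMR} found a Euclidean tangent at almost every point, and Mondino and Naber \cite{MN} proved rectifiability. Both results use the splitting theorem. That theorem fails in general $\cd(K,N)$ spaces, which include all finite-dimensional normed spaces, and their rectifiability is a long-standing problem, see \cite{MMR,MR}.

Sub-Finsler geometry provides the first test cases. The sub-Riemannian Heisenberg group is unrectifiable and satisfies the weaker measure contraction property $\MCP(0,5)$ \cite{Jui}. Borza, Magnabosco, Rossi and Tashiro showed that its optimal exponent takes every value in $[5,\infty)$ as the norm varies \cite{BMRT2}, while no norm gives a $\cd(K,N)$ space \cite{BMRT1}. Magnabosco and Rossi \cite{MR} have just extended the latter result to all non-abelian Carnot groups. Together with the work of Magnabosco, Mondino and Rossi \cite{MMR}, this proves that a $\cd(K,N)$ space is rectifiable under two assumptions. The first is that its metric tangent is unique almost everywhere. The second is that, for some $s>0$,
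\begin{equation}\label{eq:densities}
0<\liminf_{r\to0}\frac{\m(B_r(x))}{r^s}\le\limsup_{r\to0}\frac{\m(B_r(x))}{r^s}<\infty\qquad\text{for $\m$-a.e. }x.
\end{equation}
In the non-collapsed case $s=N$, Li \cite{Li} removed the first assumption, even for $\MCP(K,N)$ spaces.

Uniqueness of tangents forces them to be Carnot groups. Without it, one also has to exclude fractal spaces with a Poincar\'e inequality, such as those of \cite{Laa,KS}, which have no group structure and may have non-integer dimension. In this paper we do so in low dimension.

By Cheeger's theorem \cite{Che}, a $\cd(K,N)$ space has a finite-dimensional cotangent space at almost every point. Its dimension is called the \emph{analytic dimension}, and we let $\X_k$ be the set where it equals $k$. We call a set $E\subset\X$ \emph{$k$-rectifiable} if it has the following three properties:
\begin{itemize}
\item up to an $\m$-null set, $E$ is a countable union of bi-Lipschitz images of subsets of $\R^k$;
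\item $\m|_E\ll\mathcal H^k$;
\item at $\m$-a.e.\ point of $E$ the measured tangent of $\X$ is unique, and it is a $k$-dimensional normed space with a multiple of the Lebesgue measure.
\end{itemize}
We call $\X$ \emph{rectifiable} if $\X_k$ is $k$-rectifiable for every $k$.

\begin{theorem}[Structure in low dimension]\label{thm:main}
Let $(\X,\di,\m)$ be a $\cd(K,N)$ space.
\begin{enumerate}
\item[(i)] If $N\le3$, then $\X$ is rectifiable.
\item[(ii)] If $N\le4$, then at $\m$-a.e.\ point some tangent is a normed space with a multiple of the Lebesgue measure.
\end{enumerate}
\end{theorem}

Parts (i) and (ii) are the analogues of the theorems of \cite{MN} and \cite{GMR}, with the curvature-dimension condition as the only hypothesis. Our second result allows any $N$. It removes the uniqueness of tangents from \cite{MMR,MR} in dimension less than four.

\begin{theorem}[Rectifiability without uniqueness of tangents]\label{thm:ahlfors}
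Let $(\X,\di,\m)$ be a $\cd(K,N)$ space, $N<\infty$, satisfying \eqref{eq:densities} for some real $s<4$. Then $s$ is an integer and $\X$ is $s$-rectifiable.
\end{theorem}

We say that $\m$ has \emph{growth order $s$ at $x$} if, for some $C=C(x)$,
\begin{equation}\label{eq:growth}
\m(B_R(x))\le C\,(R/r)^s\,\m(B_r(x))\qquad\text{for all }0<r\le R\le1 .
\end{equation}
This holds everywhere with $s=N$ by the Bishop--Gromov inequality, and almost everywhere under \eqref{eq:densities}. The next theorem has no restriction on the dimension.

\begin{theorem}[Dimension gap]\label{thm:gap}
Let $(\X,\di,\m)$ be a $\cd(K,N)$ space, $N<\infty$.
\begin{enumerate}
\item[(i)] The set of points of $\X_k$ at which $\m$ has growth order $k+1$ is $k$-rectifiable. In particular, $\X_k$ is $k$-rectifiable whenever $k\ge N-1$.
\item[(ii)] The set $\X_1$ is $1$-rectifiable.
\end{enumerate}
\end{theorem}

We do not settle the rectifiability of general $\cd(K,N)$ spaces with $N>3$, see Remark \ref{rmk:open}.

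\paragraph{Strategy of the proofs.}
Blowing up a Cheeger chart gives a tangent $\Y$ with a submetry $\pi$ onto a normed space $V$, cf.\ \cite{Che,CKS}. Rectifiability follows if $\pi$ is always injective. The lifts of parallel lines of $V$ transport mass optimally and with constant entropy, so they form an equality case of the $\cd$ condition. We perturb this equality case with a transport problem in which both marginals are penalized in $L^2$. Entropy convexity is used only at one endpoint of one Wasserstein geodesic, and so branching causes no difficulty.

In Section \ref{sec:gap} we deduce that $\pi^{-1}(\Omega)$ is connected for every bounded open convex $\Omega\subset V$. A non-trivial fibre then contributes a full extra dimension, which leads to Theorem \ref{thm:gap}(i). In Section \ref{sec:rigidity} we assume that $\pi$ is a chart on $\Y$ and that $\dim V\le2$. Applying the same transport problem in thin slabs, we prove that the lifted lines are the orbits of isometric flows, and hence that $\Y=V$. Section \ref{sec:proofs} combines the two results by taking tangents of tangents, as in \cite{GMR}.

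\section{Preliminaries}

\subsection{The $\cd(K,N)$ condition and Cheeger's calculus}

We use Sturm's definition of $\cd(K,N)$ \cite{Stu}, with $K\in\R$ and $N\in(1,\infty)$. Our spaces have more than one point and $\m$ has full support. They are proper, geodesic and locally doubling, and spheres are $\m$-null. A \emph{tangent} at $x$ is a pointed measured Gromov--Hausdorff limit of $(\X,\di/r_n,\m/\m(B_{r_n}(x)),x)$ with $r_n\to0$. Tangents are $\cd(0,N)$ spaces, and we denote their distance and measure again by $\di$ and $\m$. We write $\Ent(\rho\m)=\int\rho\log\rho\de\m$, and $\|\cdot\|_2$ and $(\cdot,\cdot)$ for the norm and scalar product of $L^2(\m)$. We use the following known results.

\begin{enumerate}
\item[(F1)] In a $\cd(0,N)$ space, two compactly supported measures with the same mass and bounded densities are joined by a $W_2$-geodesic with $\Ent(\mu_t)\le(1-t)\Ent(\mu_0)+t\Ent(\mu_1)$ \cite{Stu}. They are also joined by a $W_2$-geodesic with uniformly bounded densities. Every $\cd(K,N)$ space supports a local weak $(1,1)$-Poincar\'e inequality \cite{Raj}.

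\item[(F2)] Almost all of $\X$ is covered by countably many charts $(U,\pi)$, where $\pi:\X\to\R^k$ is Lipschitz and $k$ is bounded in terms of $N$. For every Lipschitz $f$ and a.e.\ $x\in U$ there is a unique covector $df(x)$ with
\[
f(y)-f(x)=\la df(x),\pi(y)-\pi(x)\ra+o(\di(x,y)).
\]
The pointwise Lipschitz constant of $p\circ\pi$ at $x$ defines a norm $|p|$ on $T_x^*\X=(\R^k)^*$, and $|df|$ is the minimal weak upper gradient of $f$ \cite{Che}. The descending slope of $f$ is an upper gradient, so it also equals $|df|$ a.e. The space $T_x\X$ carries the dual norm. Moreover $\pi_\#(\m|_U)\ll\Leb^k$ \cite{DMR}.

\item[(F3)] If $f$ is Lipschitz, then at a.e.\ $x$ every blow-up $b$ of $f$ on a tangent satisfies $|db|=\Lip(b)=|df|(x)$ a.e., and $b$ minimizes $\int|db|^2\de\m$ under compactly supported perturbations \cite[Thm.\ 10.2]{Che}.

\item[(F4)] For a.e.\ $x$, every tangent of a tangent at $x$, taken at any base point, is a tangent at $x$ \cite[Thm.\ 3.2]{GMR}.

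\item[(F5)] Along a sequence of rescalings converging to a tangent, let $u_n\to u$ be uniformly Lipschitz functions and let $B_n\to B$ be balls. Then $\int_B|du|^2\de\m\le\liminf_n\int_{B_n}|du_n|^2\de\m_n$. This is the lower bound of \cite[Thm.\ 6.8]{GMS}, applied to $\min\{\dist(u_n,\eps\mathbb Z),(r-\di_n(o_n,\cdot))_+\}$, where $B_n=B_r(o_n)$, followed by $\eps\to0$.

\item[(F6)] For Lipschitz $f$, the function $Q_tf(y)=\inf_x\{f(x)+\di(x,y)^2/2t\}$ is Lipschitz in $(t,y)$ and satisfies $\partial_tQ_tf+\frac12|dQ_tf|^2=0$ a.e.\ \cite[Sec.\ 3]{AGS}.
\end{enumerate}

\subsection{Fibred spaces}

Let $(V,\|\cdot\|)$ be a finite-dimensional normed space. A unit covector $\ell\in V^*$ is \emph{smooth} if there is only one unit vector $e$ with $\ell(e)=1$. Such a vector $e$ is called \emph{exposed}. The unit ball is the closed convex hull of the exposed vectors.

\begin{definition}\label{def:fibred}
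A \emph{fibred space} is a $\cd(0,N)$ space $\Y$ with a $1$-Lipschitz map $\pi:\Y\to V$ such that, for every unit covector $\ell$, the function $b=\ell\circ\pi$ has the following properties.
\begin{enumerate}
\item[(a)] $|db|=1$ a.e.
\item[(b)] If $\ell$ is smooth, then for a.e.\ $y$ the function $\frac12|\cdot|^2$ on $T_y^*\Y$ is differentiable at $db(y)$. Its derivative $\nabla b(y)\in T_y\Y$ satisfies $\int\la d\varphi,\nabla b\ra\de\m=0$ for all $\varphi\in\Lip_c(\Y)$.
\end{enumerate}
A fibred space is \emph{horizontal} if its analytic dimension is $\dim V$ almost everywhere.
\end{definition}

In (b) we have $|\nabla b|=1$ and $d\pi(\nabla b)=e$, because $d\pi(\nabla b)$ has norm at most $1$ and $\ell$ takes the value $1$ on it. By (a), the analytic dimension of a fibred space is at least $\dim V$. In a horizontal space $\pi$ is therefore a chart, and it identifies a.e.\ $T_y\Y$ isometrically with $V$. Since exposed vectors span $V$, property (b) then gives
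\begin{equation}\label{eq:div}
\int\partial_v\varphi\de\m=0\quad\text{for all }v\in V,\ \varphi\in\Lip_c(\Y),\qquad\text{where }\partial_v\varphi:=\la d\varphi,v\ra .
\end{equation}

A \emph{blow-up} of a chart $(U,\pi)$ at $x$ is a tangent $\Y$ together with a limit of the maps $(\pi-\pi(x))/r_n$. We denote this limit again by $\pi$.

\begin{prop}\label{prop:blowup}
For a.e.\ $x\in U$, every blow-up of $(U,\pi)$ at $x$ is a fibred space over $V=T_x\X$.
\end{prop}

\begin{proof}
Apply (F3) to a countable dense set of covectors. By continuity, every $b=\ell\circ\pi$ with $\|\ell\|=1$ is $1$-Lipschitz, satisfies (a) and minimizes the energy. We may assume that $x$ is a density point of $U$ and a point of approximate continuity of the cotangent norms.

Let $\ell$ be smooth, let $\varphi$ be Lipschitz on $\Y$, and approximate $\varphi$ by uniformly Lipschitz functions on the rescaled spaces. We have $\|\ell+\sigma p\|^2+\|\ell-\sigma p\|^2-2=o(\sigma)$, uniformly for bounded $p\in V^*$. Hence (F5) gives, on every ball $B$,
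\[
\int_B\big(|db+\sigma d\varphi|^2+|db-\sigma d\varphi|^2-2\big)\de\m\le o(\sigma).
\]
By convexity, the two one-sided derivatives of $|\cdot|^2$ at $db$ in the direction $d\varphi$ agree a.e. Letting $\varphi$ range over the coordinates of the charts of $\Y$, we obtain the differentiability in (b). The integral identity in (b) is then the Euler--Lagrange equation of $b$.
\end{proof}

For $A\subset\Y$ and $v\in V$, set
\[
A+v:=\{y\in\Y:\ \pi(y)-\pi(x)=v\text{ and }\di(x,y)=\|v\|\text{ for some }x\in A\}.
\]
If $v$ is a multiple of an exposed vector, then $\pi$ is affine along every geodesic between two such points $x$ and $y$. The next lemma is a version of results of \cite{Che,CKS}.

\begin{lemma}\label{lem:lines}
Let $(\Y,\pi)$ be a fibred space.
\begin{enumerate}
\item[(i)] $\m(A+te)\ge\m(A)$ for every compact $A$, every exposed $e$ and every $t\in\R$.
\item[(ii)] $\{y\}+v\ne\emptyset$ for every $y\in\Y$ and $v\in V$.
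\item[(iii)] If $\pi$ is injective, then it is an isometry onto $V$ and $\pi_\#\m$ is a multiple of the Lebesgue measure.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $-e$ is also exposed, we may take $t>0$. Fix a Euclidean norm $|\cdot|_0$ on $V$. For a finite set $A'\subset A$, put
\[
D_t(y)=\min_{x\in A'}\big\{(\di(x,y)-t)_++|\pi(y)-\pi(x)-te|_0\big\}.
\]
Then $\partial_tD_t+\la dD_t,\nabla b\ra\le0$ a.e. By (b), $\int(1-D_t/\eps)_+\de\m$ is non-decreasing in $t$. Letting $A'$ increase to a dense subset of $A$, and then $\eps\to0$, gives (i).

Applied to small closed balls, (i) gives (ii) for multiples of exposed vectors. The general case follows by concatenation and compactness. If $\pi$ is injective, (ii) shows that it is an isometry, and (i) shows that $\pi_\#\m$ is translation invariant.
\end{proof}

\begin{corollary}\label{cor:criterion}
Let $(U,\pi)$ be a chart of dimension $k$ and let $E\subset U$. If $\pi$ is injective on every blow-up at a.e.\ point of $E$, then $E$ is $k$-rectifiable.
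\end{corollary}

\begin{proof}
By Proposition \ref{prop:blowup} and Lemma \ref{lem:lines}(iii), at a.e.\ $x\in E$ the only tangent is $T_x\X$, and $\liminf_{y\to x}|\pi(y)-\pi(x)|/\di(x,y)>0$. Hence almost all of $E$ splits into countably many sets on which $\pi$ is bi-Lipschitz. Absolute continuity follows from (F2).
\end{proof}

\section{A penalized transport problem}

Let $(\Y,\pi)$ be a fibred space, $\ell$ a unit covector and $b=\ell\circ\pi$. We work with the cost
\begin{equation}\label{eq:cost}
c_t(x,y):=\frac{\di(x,y)^2}{2t}-b(y)+b(x)+\frac t2=\frac{(\di(x,y)-t)^2}{2t}+\big(\di(x,y)-b(y)+b(x)\big),
\end{equation}
and we put $c=c_1$. Both terms on the right are non-negative. This cost has the same optimal plans as $\di^2$. If $\ell$ is smooth and exposes $e$, then $c(x,y)=0$ if and only if $y\in\{x\}+e$, and $\pi(y)-\pi(x)$ is close to $e$ when $c(x,y)$ is small.

As in the minimizing movement scheme of \cite{JKO}, penalizing the marginals ties their densities to the Kantorovich potentials.

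\begin{lemma}\label{lem:penalized}
Let $A_0,A_1\subset\Y$ be closures of non-empty bounded open sets, and let $g_i$ be Lipschitz on $A_i$. Let $D\subset A_1$ be a Borel set, possibly empty, and let $\kappa\ge0$. There is a finite measure $\gamma\ge0$ on $A_0\times A_1$, with marginals $\rho_0\m$ and $\rho_1\m$, such that:
\begin{enumerate}
\item[(i)] $\rho_0$ is Lipschitz on $A_0$, with constant at most $\Lip(g_0)+\Lip(c|_{A_0\times A_1})$;
\item[(ii)] if $\psi:=g_0+\rho_0$ and $S(y):=\min_{x\in A_0}\{\psi(x)+c(x,y)\}$, then $S(y)=\psi(x)+c(x,y)$ for $\gamma$-a.e.\ $(x,y)$;
\item[(iii)] $\rho_1=\kappa$ on $D$, and $\rho_1=(-S-g_1)_+$ on $A_1\setminus D$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the direct method, there is a minimizer $\gamma$ of
\[
\int\big(c(x,y)+g_0(x)+g_1(y)\big)\de\gamma+\tfrac12\|\rho_0\|_2^2+\tfrac12\|\rho_1\|_2^2
\]
among non-negative measures on $A_0\times A_1$ with $L^2$ marginals and $\rho_1=\kappa$ on $D$. For the moment define $S$ with an essential infimum; it is a continuous function. Replacing the first marginal of a portion of $\gamma$ by a measure with bounded density is an admissible variation. It gives $\psi(x)+c(x,y)\le S(y)$ for $\gamma$-a.e.\ $(x,y)$.

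By definition of $S$, for a.e.\ $x$ we have $\psi(x)\ge\hat\psi(x):=\max_{y\in A_1}\{S(y)-c(x,y)\}$. Equality therefore holds a.e.\ on $\{\rho_0>0\}$, so $\rho_0=(\hat\psi-g_0)_+$ a.e. This proves (i) and (ii). Adding mass with target outside $D$ gives $S+g_1+\rho_1\ge0$ a.e.\ there. Removing such mass gives equality where $\rho_1>0$. This proves (iii).
\end{proof}

The next lemma is an ``above the tangent'' inequality for $\int\rho^2\de\m$, cf.\ \cite[Ch.\ 20]{Vil}. We derive it from the Boltzmann entropy by reweighting the plan, so that no non-branching assumption is needed.

\begin{lemma}\label{lem:entropy}
Let $\gamma$ be a compactly supported finite measure on $\Y\times\Y$ with marginals $\rho_0\m$ and $\rho_1\m$, where $\rho_0$ is Lipschitz and $\rho_1$ is bounded. Let $\psi$ be Lipschitz on an open set $O\supset\spt\rho_0$. Assume that, for $\gamma$-a.e.\ $(x,y)$, the point $x$ minimizes $\psi+c(\cdot,y)$ on $O$. Then there is a measurable vector field $v$ on $\{\rho_0>0\}$, lying in the subdifferential of $\frac12|\cdot|^2$ at $db+d\psi$, such that $|v(x)|=\di(x,y)$ for $\gamma$-a.e.\ $(x,y)$ and
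\begin{equation}\label{eq:entropy}
\|\rho_0\|_2^2-\|\rho_1\|_2^2\le-2\int\la d\rho_0,v\ra\rho_0\de\m .
\end{equation}
\end{lemma}

\begin{proof}
The plan $\rho_0(x)\gamma$ has marginals $\mu_0=\rho_0^2\m$ and $\mu_1=\bar\rho\rho_1\m$, where $\bar\rho(y)$ is the conditional expectation of $\rho_0(x)$ given $y$. By Jensen's inequality and $\log u\le u-1$,
\begin{equation}\label{eq:upper}
\begin{split}
\Ent(\mu_1)-\Ent(\mu_0)&=\int\rho_0(x)\log\frac{\bar\rho(y)\rho_1(y)}{\rho_0(x)^2}\de\gamma\\
&\le\int\rho_0(x)\log\frac{\rho_1(y)}{\rho_0(x)}\de\gamma\le\|\rho_1\|_2^2-\|\rho_0\|_2^2 .
\end{split}
\end{equation}

Let $\Pi$ be a measure on geodesics $\omega$ representing the entropy-convex geodesic $(\mu_t)$ of (F1). Put $\Psi=b+\psi$. Since $\Pi$ is optimal, for $\Pi$-a.e.\ $\omega$ the point $x=\omega_0$ minimizes $\Psi+\frac12\di(\cdot,\omega_1)^2$ on $O$. Let $s=\di(\omega_0,\omega_1)$. The descending slope of $\Psi$ at $x$ is at most $s$, so $|d\Psi(x)|\le s$ by (F2). Also $\Psi(\omega_t)-\Psi(x)\ge(t-t^2/2)s^2$ for small $t$. Thus every limit $v$ of the difference quotients of $\omega$ at $t=0$, computed in a chart, satisfies $|v|\le s$ and $\la d\Psi,v\ra\ge s^2$. It follows that $|v|=|d\Psi|=s$ and that $v$ lies in the stated subdifferential. The same reasoning gives $|d\Psi(x)|=\di(x,y)$ for $\gamma$-a.e.\ $(x,y)$. We now define $v(x)$ to be a measurable choice of a minimizer of $\la d\rho_0(x),\cdot\ra$ on the subdifferential.

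Let $A$ be a compact set containing the supports of all $\mu_t$, and let $L=\Lip(\rho_0)\operatorname{diam}A$. Apply $u\log u\ge u\log w+u-w$ on $A$, with $u$ the density of $\mu_t$ and $w=\max\{\rho_0,Lt\}^2$. This gives
\[
\Ent(\mu_t)-\Ent(\mu_0)\ge2\int\log\frac{\max\{\rho_0(\omega_t),Lt\}}{\rho_0(\omega_0)}\de\Pi-L^2t^2\m(A).
\]
The logarithm is at least $-2Lt/\rho_0(\omega_0)$, and $1/\rho_0\in L^1(\mu_0)$. Divide by $t$ and use (F1) and Fatou's lemma to get $\Ent(\mu_1)-\Ent(\mu_0)\ge2\int\la d\rho_0,v\ra\rho_0\de\m$. Together with \eqref{eq:upper}, this proves \eqref{eq:entropy}.
\end{proof}

\section{The dimension gap}\label{sec:gap}

In this section we prove Theorem \ref{thm:gap}(i). We first show that separate sheets of a fibred space cannot merge along an exposed direction.

\begin{lemma}\label{lem:clopen}
Let $(\Y,\pi)$ be a fibred space, $\Omega\subset V$ an open set, $e$ an exposed vector and $t>0$. If $C$ is relatively open and closed in $\pi^{-1}(\Omega)$, then $C+te$ is relatively open and closed in $\pi^{-1}(\Omega+te)$.
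\end{lemma}

\begin{proof}
By scaling, assume $t=1$. Let $\ell$ expose $e$ and put $E(y)=\inf_{x\in C}c(x,y)$. Inside $\pi^{-1}(\Omega+e)$ the set $C+e$ is the zero set of the continuous function $E$, so it is relatively closed. Suppose that some $y_0\in C+e$ is not an interior point. For small $\eps>0$ the set
\[
A=\{x\in\overline C:\ c(x,y)\le2\eps\text{ for some }y\in\overline B_\eps(y_0)\}
\]
is compact and projects into $\Omega$, so $A\subset C$. Choose a ball $D\subset B_\eps(y_0)$ on which $0<E<\eps$.

Let $\chi\in\Lip_c(C)$ satisfy $0\le\chi\le1$ and $\chi=1$ on $A$. Choose $A_0\subset C$ containing $\spt\chi$ in its interior, and $A_1\supset D\cup(A_0+e)$. For small $\sigma>0$, apply Lemma \ref{lem:penalized} with
\[
g_0=-\sigma\chi,\qquad g_1=0,\qquad\kappa=\sigma/4 .
\]
Write $\rho_0=\rho'+\rho''$, where $\rho''\m$ is the first marginal of the part of $\gamma$ with target in $D$.

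Since $\psi\ge-\sigma$, we have $\rho_1\le\sigma$. The functions $\rho_0$ are thus uniformly Lipschitz with mass $O(\sigma)$, so $\psi\to0$ uniformly as $\sigma\to0$. For $\gamma$-a.e.\ $(x,y)$ with $y\in D$, we get $c(x,y)\le\eps+\operatorname{osc}\psi\le2\eps$. Hence $\rho''$ is concentrated on $A$. For $\gamma$-a.e.\ $(x,y)$ with $y\notin D$, we have $\psi(x)\le S(y)<0$, so $\chi(x)>0$. Therefore $\spt\rho_0\subset\spt\chi$, and Lemma \ref{lem:entropy} applies.

Put $h(p)=\frac12|db+p|^2-\frac12-\la p,\nabla b\ra\ge0$. Then $v-\nabla b$ is a subgradient of $h$ at $d\psi$. By Definition \ref{def:fibred}(b), we may replace $v$ by $v-\nabla b$ in \eqref{eq:entropy}. This gives
\[
\|\rho_0\|_2^2-\|\rho_1\|_2^2\le2\int\la dg_0-d\psi,v-\nabla b\ra\rho_0\de\m\le2\int h(-\sigma d\chi)\rho_0\de\m\le o(\sigma)\|\rho_0\|_2 .
\]
The last step uses the differentiability in (b) and dominated convergence. Since $\|\rho_1\|_2=O(\sigma)$, we conclude that
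\begin{equation}\label{eq:nocompression}
\|\rho_0\|_2^2\le\|\rho_1\|_2^2+o(\sigma^2).
\end{equation}

Let $q=(-\psi)_+$ and $\tilde\rho=\rho_1\mathbf 1_{A_1\setminus D}$. For $\lambda>0$, the set $\{q\ge\lambda\}+e$ is disjoint from $D$, and $\tilde\rho\ge\lambda$ on it. Lemma \ref{lem:lines}(i) gives $\|q\|_2\le\|\tilde\rho\|_2$. Moreover $\tilde\rho(y)\le q(x)$ for $\gamma$-a.e.\ $(x,y)$, so $\|\tilde\rho\|_2^2\le(q,\rho')$. These two inequalities imply $\|\rho'-q\|_2^2\le\|\rho'\|_2^2-\|\tilde\rho\|_2^2$. With \eqref{eq:nocompression}, we obtain
\[
\|\rho'-q\|_2^2+(2\rho'+\rho'',\rho'')\le\kappa^2\m(D)+o(\sigma^2).
\]
On $A$ we have $\sigma=\rho_0-\psi\le2\rho'+\rho''+|\rho'-q|$. Multiply by $\rho''$, whose integral is $\kappa\,\m(D)$, and integrate:
\[
\sigma\kappa\,\m(D)\le(2\rho'+\rho'',\rho'')+\|\rho'-q\|_2\|\rho''\|_2\le2\kappa^2\m(D)+o(\sigma^2).
\]
This is impossible for $\kappa=\sigma/4$ and $\sigma$ small.
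\end{proof}

\begin{prop}\label{prop:connected}
In a fibred space, $\pi^{-1}(\Omega)$ is path connected for every bounded open convex $\Omega\subset V$.
\end{prop}

\begin{proof}
Let $C$ be relatively open and closed in $\pi^{-1}(\Omega)$, and let $e$ be exposed. Suppose that $0\le s<t$ and $\pi(y)\in(\Omega+se)\cap(\Omega+te)$. We claim that $y\in C+te$ if and only if $y\in C+se$.

If $y\in\{x\}+te$ with $x\in C$, take a geodesic from $x$ to $y$. Its initial part of length $t-s$ projects into $\Omega$ by convexity, so it stays in $C$. Thus $y\in C+se$. Conversely, if $y\in\{x'\}+se$ with $x'\in C$, choose $x\in\{x'\}+(s-t)e$. A geodesic from $x'$ to $x$ projects into $\Omega$, so $x\in C$ and $y\in C+te$.

By the claim and Lemma \ref{lem:clopen}, for any $T>0$ the set $\bigcup_{0\le t\le T}(C+te)$ is relatively open and closed in $\pi^{-1}(\Omega+[0,T]e)$, and it meets $\pi^{-1}(\Omega)$ in $C$. Repeat this with $\pm e_1,\dots,\pm e_k$, where the $e_i$ form a basis of exposed vectors. We extend $C$ to a relatively open and closed subset of the preimage of an arbitrarily large ball. Any two points of $\Y$ are joined by a geodesic, so $C$ is empty or all of $\pi^{-1}(\Omega)$. Finally, a connected open subset of a geodesic space is path connected.
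\end{proof}

We now return to $\X$. The following argument compares the volume of a Lipschitz image with the volume of the holes of a large subset. Such comparisons are familiar in quantitative rectifiability, cf.\ \cite{Dav,Bat}.

\begin{proof}[Proof of Theorem \ref{thm:gap}(i)]
Let $(U,\pi)$ be a chart of dimension $k$ with $U$ compact. In this proof $|\cdot|$ is the Euclidean norm. An \emph{$r$-chain over $a\in\R^k$} is a finite sequence of points of $\X$ at which $|\pi-a|\le r$, with consecutive points at distance at most $r$.

\medskip\noindent\textbf{Step 1: Reduction to a uniform set.}
For a.e.\ $x\in U$ there are $\Lambda,\Lambda'\ge1$ and $r_0>0$ such that the following holds for all $r<r_0$ and $a\in\R^k$.
\begin{enumerate}
\item[(R1)] If $y\in B_{2r}(x)$ and $|\pi(y)-a|\le r$, there is $\tilde y\in B_{\Lambda r}(y)$ with $|\pi(\tilde y)-a|\le r/4$.
\item[(R2)] Any two points of $B_{(\Lambda+3)r}(x)$ at which $|\pi-a|\le r/4$ are joined by an $(r/2)$-chain over $a$ contained in $B_{\Lambda'r}(x)$.
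\end{enumerate}
Indeed, choose $\Lambda$ larger than the $T_x\X$-norm of every Euclidean unit vector. If (R1) failed along $r_n\to0$, a blow-up would contradict Lemma \ref{lem:lines}(ii). If (R2) failed along $r_n\to0$ with $\Lambda'=n$, a blow-up would contradict Proposition \ref{prop:connected} for a Euclidean ball of radius $1/3$.

Let $G\subset U$ be a set on which (R1), (R2) and \eqref{eq:growth} with $s=k+1$ hold with fixed constants. Let $x$ be a density point of $\overline G$ at which all blow-ups are fibred. By Corollary \ref{cor:criterion} and a countable decomposition, it suffices to prove that $\pi$ is injective on these blow-ups.

\medskip\noindent\textbf{Step 2: Lipschitz images are null.}
Let $f:\X\to\R$ be Lipschitz and put $\Phi=(\pi,f)$. We claim that $\Leb^{k+1}(\Phi(\overline G))=0$. We have $r^{k+1}\le C\m(B_r(z))$ for $z\in\overline G$ and $r\le1$, and thus $\Leb^{k+1}(\Phi(B_{5r}(z)))\le C\m(B_r(z))$. By the $5r$-covering lemma, $\Phi$ maps $\m$-null subsets of $\overline G$ to null sets. Where $f$ is differentiable with respect to $\pi$, the set $\Phi(B_{5r}(z))$ lies within $o(r)$ of a hyperplane, so its measure is $o(\m(B_r(z)))$. A second application of the covering lemma proves the claim.

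\medskip\noindent\textbf{Step 3: Refining chains.}
Suppose that a blow-up at $x$, along scales $R_n\to0$, has two distinct points in one fibre. Multiplying the scales by a constant, we may assume that their distance is $3$. Approximate them by $y_n,y_n'\in\X$, and put
\[
f=\di(y_n,\cdot),\qquad\Phi=(\pi,f),\qquad M=2\Lambda,\qquad\bar r=R_n/(2M).
\]
Consider the pairs $(a,t)$ with $|a-\pi(y_n)|<\bar r/4$ and $R_n<t<2R_n$. They form a set $W_n\subset\R^{k+1}$ whose measure is a fixed multiple of $R_n^{k+1}$. All constants below are independent of $n$ and of $(a,t)\in W_n$.

Call an $r$-chain over $a$ \emph{crossing} if it starts in $\{f\le t-Mr\}$, ends in $\{f\ge t+Mr\}$, and satisfies $|f-t|\le(M+1)r$ throughout. Any $r$-chain over $a$ with the first two properties has a crossing subchain. By Proposition \ref{prop:connected}, for large $n$ the points $y_n$ and $y'_n$ are joined by an $\bar r$-chain over $a$ inside $B_{CR_n}(x)$. So a crossing $\bar r$-chain exists.

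Suppose that every point of a crossing $r$-chain is within distance $r$ of $G$. Move each point using (R1), and join consecutive new points using (R2). The values of $f$ at the endpoints change by at most $\Lambda r=Mr/2$. We obtain a crossing $(r/2)$-chain in the $(\Lambda'+2)r$-neighbourhood of the old one. Repeat this as long as possible. All the chains stay in a ball $B_{C_1R_n}(x)$.

If the process never stops, then $(a,t)\in\Phi(\overline G)$. If it stops, some point $y\in B_{C_1R_n}(x)\setminus\overline G$ satisfies
\[
|\Phi(y)-(a,t)|\le Cd_y,\qquad d_y:=\dist(y,G).
\]

\medskip\noindent\textbf{Step 4: Conclusion.}
Apply the covering lemma to the balls $B_{d_y/2}(y)$ with $y\in B_{C_1R_n}(x)\setminus\overline G$. We get a disjoint subfamily, with centres $z_i$, such that the balls $B_{Cd_{z_i}}(\Phi(z_i))$ cover all pairs $(a,t)$ for which the process stops. By doubling, and by \eqref{eq:growth} at a point of $G$ near $z_i$,
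\[
d_{z_i}^{k+1}\le CR_n^{k+1}\,\frac{\m(B_{d_{z_i}/2}(z_i))}{\m(B_{R_n}(x))}.
\]
These pairs therefore have outer measure at most
\[
CR_n^{k+1}\,\frac{\m(B_{2C_1R_n}(x)\setminus\overline G)}{\m(B_{R_n}(x))}=o(R_n^{k+1}).
\]
For large $n$, the set $\Phi(\overline G)\cap W_n$ thus has positive measure. This contradicts Step 2.
\end{proof}

\section{Rigidity of horizontal spaces}\label{sec:rigidity}

This section proves the following theorem, in which $N$ and the norm are arbitrary.

\begin{theorem}\label{thm:rigidity}
Let $(\Y,\pi)$ be a horizontal space over $V$, with $\dim V\le2$. Then $\pi$ is an isometry and $\pi_\#\m$ is a multiple of the Lebesgue measure.
\end{theorem}

A sub-Finsler Heisenberg group over a plane has all the properties of a horizontal space except the $\cd$ condition. Thus Theorem \ref{thm:rigidity} extends the failure of that condition for the Haar measure, proved in \cite{BMRT1}, to spaces with no group structure.

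We begin by selecting good directions on the unit circle. A related rescaling of the norm is used in \cite[Sec.\ 3]{MR}.

\begin{definition}\label{def:round}
A unit vector $e\in V$ is \emph{round} if the following holds for every $\eta\in(0,1]$. There are $M\ge1$, unit vectors $e_n\to e$, unit covectors $\ell_n$ with $\ell_n(e_n)=1$, and numbers $\sigma_n\in(0,1]$ and $\delta_n\to0^+$, such that
\begin{align}
\|e_n+\xi\|&\le1+M\sigma_n\delta_n&&\text{for }\xi\in\ker\ell_n,\ \|\xi\|\le\delta_n,\label{eq:round1}\\
\sigma_n\|v-e_n\|&\le1-\ell_n(v)+\eta\sigma_n\delta_n&&\text{for }\|v\|=1.\label{eq:round2}
\end{align}
\end{definition}

If $e$ is round, then so is $-e$.

\begin{lemma}\label{lem:round}
If $\dim V\le2$, the round vectors span $V$.
\end{lemma}

\begin{proof}
If $\dim V=1$, or if $e$ is a corner of the unit circle, there are $\ell$ and $\sigma\in(0,1]$ with $\sigma\|v-e\|\le1-\ell(v)$ for all unit $v$. Then $e$ is round, with $M=1/\sigma$.

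In general, write the unit circle locally as the graph of a convex function $u$. The measure $u''$ cannot be concentrated on one pair of antipodal points. It therefore suffices to show that $u''$-a.e.\ non-atomic point $t_0$ gives a round vector. At a.e.\ such point, $u''$ has a non-zero tangent measure \cite[Thm.\ 2.5]{Pre}. So there are $r_n,\lambda_n\to0^+$ such that
\[
u_n(s):=\frac{u(t_0+r_ns)-u(t_0)-u'(t_0)r_ns}{r_n\lambda_n}
\]
converges locally uniformly to a finite, convex, non-affine function $w$ on $\R$.

Choose $p$ strictly between the asymptotic slopes of $w$ and different from the slopes of its affine pieces. Then $w(s)-ps$ has a unique minimum point, and minimum points $s_n$ of $u_n(s)-ps$ converge to it. Let $v_n(s)$ be the point of the circle with parameter $t_0+r_ns$. Put $e_n=v_n(s_n)$, and let $\ell_n$ define the supporting line at $e_n$ with slope $u'(t_0)+\lambda_np$. Up to factors bounded above and below,
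\[
1-\ell_n(v_n(s))\simeq r_n\lambda_n\big(u_n(s)-u_n(s_n)-p(s-s_n)\big),\qquad\|v_n(s)-e_n\|\simeq r_n|s-s_n|.
\]
By convexity and uniqueness of the minimum point, there is $\beta=\beta(\eta)>0$ such that $1-\ell_n(v)\ge\beta\lambda_n\|v-e_n\|$ for $v=v_n(s)$ with $|s-s_n|\ge\eta$ and $n$ large. After decreasing $\beta$, this also holds outside the graph, because $\ell_n$ is monotone on both arcs from $e_n$ to $-e_n$. Thus \eqref{eq:round2} holds with $\sigma_n=\beta\lambda_n$ and $\delta_n=Cr_n$. The local bounds on $u_n$ give \eqref{eq:round1} for a suitable $M$.
\end{proof}

For the rest of the section, $(\Y,\pi)$ is horizontal. Given a unit covector $\ell$ and a unit vector $e$ with $\ell(e)=1$, put
\[
h(p)=\tfrac12\|\ell+p\|^2-\tfrac12-\la p,e\ra\ge0 .
\]
For Lipschitz $\psi$, let $\psi_t(y)=\inf_x\{\psi(x)+c_t(x,y)\}$ and $\psi_0=\psi$. Since $b+\psi_t-t/2=Q_t(b+\psi)$, fact (F6) reads
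\begin{equation}\label{eq:HJ}
(\partial_t+\partial_e)\psi_t=-h(d\psi_t).
\end{equation}
The next lemma is the main estimate. It produces solutions of \eqref{eq:HJ} for which the right-hand side is small in a thin moving slab.

\begin{lemma}\label{lem:slab}
Assume that $\ell,e,\sigma,\delta,\eta$ satisfy \eqref{eq:round2}, with $\sigma\le1$. Let $0<\alpha\le1/2$ and $b_0\in\R$, and put
\[
u_t=b-b_0-t,\qquad W_t=\frac{u_t^2}{64\alpha},\qquad\Sigma=\{|u_0|<8\alpha\}.
\]
Let $g\in\Lip_c(\Y)$ satisfy $-\alpha\le g\le0$, and $\|dg\|\le\sigma/2$ a.e.\ on $\Sigma$. Then there is a Lipschitz function $\rho_0\ge0$, vanishing where $g+W_0\ge0$, such that the functions
\[
\psi=\min\{g+W_0+\rho_0,0\},\qquad q_t=(-\psi_t-W_t)_+
\]
satisfy
\begin{equation}\label{eq:slab}
\|\rho_0-q_0\|_2^2+2\int_0^1\!\!\int q_t\,h(d\psi_t)\de\m\de t\le2\alpha\int_\Sigma\big(\eta\sigma\delta\,\mathbf 1_{\{dg\ne0\}}+16\alpha|\partial_eg|^2\big)\de\m .
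\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:penalized} with $g_0=g+W_0$, $g_1=W_1$, $D=\emptyset$ and large balls $A_0,A_1$. For $\gamma$-a.e.\ $(x,y)$,
\[
(g+W_0+\rho_0)(x)+c(x,y)=-\rho_1(y)-W_1(y)<0 .
\]
Hence $\rho_0$ vanishes where $g+W_0\ge0$, and in particular outside $\Sigma$. We also get $\rho_0\le\alpha$, and $c\le\alpha$ on the support of $\gamma$. Moreover $\psi=g+W_0+\rho_0$ on $\{\rho_0>0\}$, and $\rho_1=q_1$.

Since $(\partial_t+\partial_e)W_t=0$, equations \eqref{eq:HJ} and \eqref{eq:div} give
\[
\|q_1\|_2^2-\|q_0\|_2^2=2\int_0^1\!\!\int q_t\,h(d\psi_t)\de\m\de t .
\]
So the left-hand side of \eqref{eq:slab} equals $\mathcal I:=\|\rho_0\|_2^2-2(\rho_0,q_0)+\|\rho_1\|_2^2$. For $\gamma$-a.e.\ $(x,y)$ we have $q_0(x)\ge\rho_1(y)+c(x,y)+W_1(y)-W_0(x)$. Integrating this against $\gamma$ yields
\[
\mathcal I\le\|\rho_0\|_2^2-\|\rho_1\|_2^2-2\int\big(c+W_1(y)-W_0(x)\big)\de\gamma .
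\]
Now use Lemma \ref{lem:entropy}, where \eqref{eq:div} allows us to replace $v$ by $v-e$. Set $\Delta=u_1(y)-u_0(x)$ and $w=u_0(x)/(32\alpha)$, so that $|w|\le1/4$. We obtain $\mathcal I\le2\int I\de\gamma$, where
\[
I=\la dg,v-e\ra-\la d\psi,v-e\ra+w\big(\ell(v)-1-\Delta\big)-c-\frac{\Delta^2}{64\alpha}.
\]

Let $s=\|v\|=\di(x,y)$ and $\theta=s-\ell(v)\ge0$. By \eqref{eq:cost}, we have $s\le2$ and $0\le s-1-\Delta\le c$. We estimate the first three terms of $I$.
\begin{itemize}
\item We have $w(\ell(v)-1-\Delta)\le(\theta+c)/4$.
\item Since $\la\ell+d\psi,v\ra=s^2$ and $\|\ell+d\psi\|=s$, we have $\la d\psi,v-e\ra\ge s^2-s-\ell(v)+1\ge\theta$.
\item Write $v-e=(v-se)+(s-1)e$. By \eqref{eq:round2} and $\|dg\|\le\sigma/2$,
\[
\la dg,v-e\ra\le\frac\theta2+\eta\sigma\delta\,\mathbf 1_{\{dg\ne0\}}+|\partial_eg|\,|\Delta|+\frac c2 .
\]
\end{itemize}
The terms in $\theta$ and $c$ have non-positive sum, and $|\partial_eg||\Delta|-\Delta^2/(64\alpha)\le16\alpha|\partial_eg|^2$. Since $\rho_0\le\alpha\mathbf 1_\Sigma$, this proves \eqref{eq:slab}.
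\end{proof}

We now cut a Lipschitz function into thin layers, apply Lemma \ref{lem:slab} to each layer in each slab, and reassemble the results. The symbol $\iint$ denotes integration over $[0,1]\times\Y$.

\begin{prop}\label{prop:approx}
Let $\dim V\le2$, let $e$ be round and let $\eta\in(0,1]$. Take $M,e_n,\ell_n$ as in Definition \ref{def:round}. Let $\xi_n$ be a unit vector of $\ker\ell_n$, or $\xi_n=0$ if $\dim V=1$. Let $f\ge0$ be $1$-Lipschitz and supported in a ball $B$. Then, for large $n$, there are uniformly bounded Lipschitz functions $F_n\ge0$ on $[0,1]\times\Y$, supported in a fixed bounded set, such that
\begin{gather}
F_n(0,\cdot)\to f\ \text{ in }L^1(\m),\qquad\iint|(\partial_t+\partial_{e_n})F_n|\to0,\label{eq:approx1}\\
\iint|\partial_{\xi_n}F_n|\le CM\,\m(B),\qquad\iint\big(|\partial_{\xi_n}F_n|-CM\big)_+\le C\eta\,\m(B).\label{eq:approx2}
\end{gather}
The constant $C$ depends only on $N$.
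\end{prop}

\begin{proof}
Put $\eps=\eta\,\m(B)/M$. Choose a Lipschitz function $G$, supported in $2B$, with $|G|\le1$ and $\|\partial_ef-G\|_2^2<\eps$. This inequality persists with $e_n$ in place of $e$ for large $n$. Fix such an $n$. In the rest of the proof we write $\ell,e,\xi,\sigma,\delta$ for $\ell_n,e_n,\xi_n,\sigma_n,\delta_n$.

Put $a=M\delta$ and $\alpha=\sigma a/6$; both tend to $0$ as $n\to\infty$. For integers $i\ge0$ and $j$, define
\[
f_j=f-(b-j\alpha)G,\qquad g_{ij}=-\alpha\min\big\{1,(f_j/a-i)_+\big\}.
\]
On $\Sigma_j=\{|b-j\alpha|<8\alpha\}$ we have, for large $n$,
\[
\|df_j\|\le3,\qquad|\partial_ef_j|\le|\partial_ef-G|+8\alpha\Lip(G)\mathbf 1_{2B}.
\]
In particular $\|dg_{ij}\|\le\sigma/2$ on $\Sigma_j$. Apply Lemma \ref{lem:slab} to $g_{ij}$ with $b_0=j\alpha$, obtaining $\rho_0^{ij},\psi^{ij},q^{ij}$. Only finitely many $\psi^{ij}$ are non-zero. For fixed $j$ the sets $\{dg_{ij}\ne0\}$ are essentially disjoint subsets of $2B$, and the slabs $\Sigma_j$ have bounded overlap. Since $\sigma\delta=6\alpha/M$, summing \eqref{eq:slab} gives
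\begin{equation}\label{eq:sum}
\sum_{i,j}\Big(\|\rho^{ij}_0-q_0^{ij}\|_2^2+\iint q_t^{ij}\,h(d\psi_t^{ij})\Big)\le C\alpha^2\eps .
\end{equation}

Let $\zeta_j=(1-|(b-t)/\alpha-j|)_+$. These functions form a partition of unity and are annihilated by $\partial_t+\partial_e$ and by $\partial_\xi$. Fix Lipschitz functions $\Gamma,\Theta:\R\to[0,1]$ such that $\Gamma=0$ on $(-\infty,\frac12]$ and $\Gamma=1$ on $[\frac34,\infty)$, while $\Theta=1$ on $[\frac12,\frac34]$ and $\Theta=0$ outside $(\frac38,\frac78)$. With $z_{ij}=-2\psi_t^{ij}/\alpha$, define
\[
F=a\sum_{i,j}\zeta_j\,\Gamma(z_{ij}),\qquad Z=\sum_{i,j}\zeta_j\,\Theta(z_{ij}),\qquad H=\frac1\alpha\sum_{i,j}\zeta_j\,\mathbf 1_{\{z_{ij}\ge3/8\}}\,h(d\psi^{ij}_t).
\]
The function $Z$ counts the layers in transition at a given point. Where $\zeta_j>0$, the potential $W_t$ of Lemma \ref{lem:slab} is at most $\alpha/64$. There, $z_{ij}\ge3/8$ implies $q_t^{ij}\ge\alpha/8$. By \eqref{eq:sum} and \eqref{eq:HJ},
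\begin{equation}\label{eq:transport}
\iint H\le C\eps,\qquad|(\partial_t+\partial_e)F|\le CaH,\qquad|(\partial_t+\partial_e)Z|\le CH .
\end{equation}

Consider $t=0$ and a point where $\zeta_j>0$. For at most one $i$ we have $-\alpha<g_{ij}<0$, and this can happen only in $2B$. If $g_{ij}=0$, then $z_{ij}=0$. If $g_{ij}=-\alpha$ and $z_{ij}<7/8$, then $\rho_0^{ij}>\frac9{16}\alpha-\frac1{64}\alpha$ and $q_0^{ij}<\frac7{16}\alpha$, so $\rho_0^{ij}-q_0^{ij}>\alpha/16$. Let $J$ be the number of pairs $(i,j)$ for which this last inequality holds at the given point. Then $\int J\de\m\le C\eps$ by \eqref{eq:sum}. Since $-\frac a\alpha\sum_ig_{ij}=(f_j)_+$, we get
\[
Z(0,\cdot)\le\mathbf 1_{2B}+J,\qquad|F(0,\cdot)-f|\le2a(\mathbf 1_{2B}+J).
\]
With \eqref{eq:transport}, this proves \eqref{eq:approx1}. By \eqref{eq:transport} and \eqref{eq:div}, we also have, for every $t$,
\begin{equation}\label{eq:Z}
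\int Z(t,\cdot)\de\m\le C\m(B),\qquad\int(Z(t,\cdot)-1)_+\de\m\le C\eps .
\end{equation}

Finally, Young's inequality and \eqref{eq:round1} give, for every covector $p$ and large $n$,
\[
\pm\delta\la p,\xi\ra\le h(p)+\tfrac12\big(\|e\pm\delta\xi\|^2-1\big)\le h(p)+2M\sigma\delta .
\]
Apply this to $p=d\psi_t^{ij}$. Since $a/\delta=M$ and $a\sigma/\alpha=6$, we obtain $|\partial_\xi F|\le CM(H+Z)$. Now \eqref{eq:approx2} follows from \eqref{eq:transport}, \eqref{eq:Z} and $M\eps=\eta\,\m(B)$. The functions $F_n=\min\{F,\max f\}$ have all the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigidity}]
Fix a round vector $e$. We show that it generates an isometric flow.

\medskip\noindent\textbf{Step 1: Solving the transport equation.}
We consider bounded weak solutions of $(\partial_t+\partial_e)F=0$ on $[0,1)\times\Y$, tested against compactly supported Lipschitz functions. They are weakly$^*$ continuous in $t$. Let $f$ and $F_n$ be as in Proposition \ref{prop:approx}. By \eqref{eq:approx1} and \eqref{eq:div}, every weak$^*$ limit point $F$ of $(F_n)$ is such a solution, with $F(0)=f$.

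For $\tau>0$, put $F_n^\tau(t)=\frac1\tau\int_t^{t+\tau}F_n(t')\de t'$. Then
\begin{equation}\label{eq:radial}
\partial_{e_n}F_n^\tau(t)=-\frac{F_n(t+\tau)-F_n(t)}\tau+o(1)\quad\text{in }L^1([0,1-\tau]\times\Y).
\end{equation}
With \eqref{eq:approx2}, this shows that $dF_n^\tau$ is bounded in $L^1$ for fixed $\tau$. Hence $(\partial_t+\partial_e)F_n^\tau\to0$ in $L^1$. Test the equation for $F$ with $F_n^\tau$, and let $n\to\infty$ and then $\tau\to0$. We get $\|F(t)\|_2=\|f\|_2$. Also $\|F_n(t)\|_2\to\|f\|_2$ by \eqref{eq:approx1}. So $F_n(t)\to F(t)$ strongly along the subsequence.

Next, test a solution with zero initial datum against the functions $F_n^\tau$ constructed for $-e$, with time reversed. The same limits show that it vanishes. Bounded weak solutions are therefore unique. In particular $P_tf:=F(t)$ does not depend on $\eta$ or on the subsequence, and $P_t$ extends linearly to $\Lip_c(\Y)$.

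Products of approximate solutions are approximate solutions, and $\pi-te_n$ is an exact one. Consequently $P_t$ is positive and multiplicative, it preserves integrals, and
\begin{equation}\label{eq:module}
P_t\big(f\cdot(u\circ\pi)\big)=P_tf\cdot u(\pi-te)\qquad\text{for every affine }u:V\to\R .
\end{equation}
In particular, $P_tf$ and $f$ have the same distribution.

For $1$-Lipschitz $f$, \eqref{eq:approx1} and \eqref{eq:div} show that the integral of $(|F_n(t)-f|-t)_+$ tends to $0$. They then show the same for $(|F_n(t+\tau)-F_n(t)|-\tau)_+$. Thus
\begin{equation}\label{eq:timelip}
|P_{t+\tau}f-P_tf|\le\tau .
\end{equation}

\medskip\noindent\textbf{Step 2: Sobolev regularity.}
From now on, $\iint$ and $L^1$ refer to $[0,\frac12]\times\Y$. Consider sequences of functions that are Lipschitz in $y$, have uniformly bounded supports, and converge in $L^1$ together with their differentials. Let $\mathcal W$ be the space of their limits. By \eqref{eq:div}, the limit differential $dF$ depends only on $F\in\mathcal W$. The usual Leibniz and chain rules hold, and $dF=0$ a.e.\ on each level set of $F$. We claim that, for $f$ as in Proposition \ref{prop:approx} and $F(t)=P_tf$,
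\begin{equation}\label{eq:sobolev}
F\in\mathcal W,\qquad\iint\|dF\|\le C\m(B),
\end{equation}
with $C$ independent of $f$ and $B$.

Use \eqref{eq:approx2}, \eqref{eq:radial} and \eqref{eq:timelip}, letting $n\to\infty$ and then $\tau\to0$. For each $\eta$ we find Lipschitz functions $G_j\to F$ in $L^1$ with
\begin{equation}\label{eq:equi}
\iint\|dG_j\|\le CM(\eta)\,\m(B),\qquad\iint\big(\|dG_j\|-CM(\eta)\big)_+\le C\eta\,\m(B).
\end{equation}
For $r>0$, take balls $B_i$ of radius $r$ with bounded overlap, and a subordinate partition of unity $\{\chi_i\}$ made of $(C/r)$-Lipschitz functions. Let $S_rF=\sum_i\chi_i\,\m(B_i)^{-1}\int_{B_i}F\de\m$. By the Poincar\'e inequality, $\|dS_rG_j\|(y)$ is at most $C$ times the mean of $\|dG_j\|$ on $B_{Cr}(y)$. By Jensen's inequality and doubling, $S_rG_j$ satisfies \eqref{eq:equi} with a larger $C$. Letting $j\to\infty$, so does $S_rF$, for every $\eta$ and every $r$.

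The family $\{dS_rF\}_{r\le1}$ is thus uniformly integrable, while $S_rF\to F$ in $L^1$ as $r\to0$. The Dunford--Pettis theorem and Mazur's lemma give $F\in\mathcal W$. The case $\eta=1$ gives the bound in \eqref{eq:sobolev}.

\medskip\noindent\textbf{Step 3: The flow is isometric.}
Let $f\in\Lip_c(\Y)$ be $1$-Lipschitz. Take $B_i,\chi_i$ as above, and keep only the balls that meet $\spt f$. For each $i$, choose an affine function $u_i$ on $V$, with slope $p_i$ of norm at most $1$, that minimizes
\[
\beta_i:=\frac1r\sup_{B_i}|f-u_i\circ\pi| .
\]
The $\beta_i$ are uniformly bounded, and $f$ is a.e.\ differentiable with respect to $\pi$. Dominated convergence gives $\sum_i\beta_i\m(B_i)\to0$ as $r\to0$.

The functions $f_r=\sum_i\chi_i\,(u_i\circ\pi)$ converge uniformly to $f$. By \eqref{eq:module} and \eqref{eq:sobolev}, $P_tf_r=\sum_iP_t\chi_i\cdot u_i(\pi-te)$ belongs to $\mathcal W$. We have $\sum_iP_t\chi_i\le1$, with equality where $P_tf\ne0$. Hence $P_tf\sum_idP_t\chi_i=0$ a.e., and
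\[
dP_tf_r=\sum_iP_t\chi_i\;p_i+\sum_i\big(u_i(\pi-te)-P_tf\big)\,dP_t\chi_i .
\]
The first sum has norm at most $1$. By positivity and multiplicativity, $|u_i(\pi-te)-P_tf|\le\beta_ir$ where $P_t\chi_i>0$. Elsewhere $dP_t\chi_i=0$ a.e. Applying \eqref{eq:sobolev} to multiples of the $\chi_i$, we obtain
\[
\iint\big(\|dP_tf_r\|-1\big)_+\le C\sum_i\beta_i\m(B_i)\to0 .
\]
For a.e.\ $t$, the function $P_tf$ is therefore an $L^1$ limit of Lipschitz functions $w_j$ with $\int(\|dw_j\|-1)_+\de\m\to0$. Integrate $\|dw_j\|$ along the geodesic with bounded densities, given by (F1), between the normalized measures on $B_\eps(y)$ and $B_\eps(y')$. The means of $P_tf$ on these balls then differ by at most $\di(y,y')+2\eps$. Hence $P_tf$ is $1$-Lipschitz for a.e.\ $t$, and by continuity for all $t\le\frac12$.

The same holds for $-e$, and by uniqueness the operator for $-e$ is the inverse of $P_t$. So $P_t$ extends to an automorphism of the algebra $C_0(\Y)$, and $P_tf=f\circ\phi_t^{-1}$ for a homeomorphism $\phi_t$. Neither $P_t$ nor its inverse increases Lipschitz constants, so $\phi_t$ is an isometry. It also preserves $\m$. By uniqueness, the maps $\phi_t$ extend to a one-parameter group. By \eqref{eq:module} and \eqref{eq:timelip},
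\[
\pi\circ\phi_t=\pi+te,\qquad\di(y,\phi_t(y))\le|t| .
\]

\medskip\noindent\textbf{Step 4: Conclusion.}
By Lemma \ref{lem:round}, $V$ has a basis of round vectors. Each of their flows consists of measure-preserving isometries that translate $\pi$. Such maps send weak solutions of a transport equation to weak solutions of the same equation. By uniqueness, the flows commute. They define a continuous isometric action of $V$, and $\pi$ maps each orbit homeomorphically onto $V$. In particular, the orbits are closed.

The distance from one orbit is an invariant Lipschitz function. Its differential vanishes on a basis of $V$ wherever it exists, so it is constant by the Poincar\'e inequality. Hence there is only one orbit and $\pi$ is injective. We conclude by Lemma \ref{lem:lines}(iii).
\end{proof}

\section{Rectifiability and existence of normed tangents}\label{sec:proofs}

Let $n(x)$ be the largest integer that occurs as the analytic dimension, on a set of positive measure, of some tangent at $x$. It is finite by (F2).

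\begin{lemma}\label{lem:maximal}
For a.e.\ $x\in\X$, some tangent at $x$ is a horizontal space over a normed space of dimension $n(x)$.
\end{lemma}

\begin{proof}
Take a tangent with a chart of dimension $n(x)$, and blow up this chart at a generic point. By Proposition \ref{prop:blowup} we obtain a fibred space over a space of dimension $n(x)$. By (F4) it is a tangent at $x$, so its analytic dimension is at most $n(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}(ii)]
We claim that $n(x)=1$ for a.e.\ $x\in\X_1$. Given the claim, every blow-up of a chart at such a point is horizontal, and we conclude by Theorem \ref{thm:rigidity} and Corollary \ref{cor:criterion}.

Suppose that a density point $x$ of $\X_1$ has a horizontal tangent $(\Y,\pi)$ over $V$ with $\dim V\ge2$. In a plane of $V^*$, take unit covectors $\ell_0,\dots,\ell_m=-\ell_0$ in order along a half circle. Let $e_j$ be unit vectors of the dual plane with $\ell_j(e_j)=1$. They are in cyclic order, so $\sum_j\|e_j-e_{j+1}\|$ is bounded by the length of the unit circle. Moreover
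\[
2-\|\ell_j+\ell_{j+1}\|\le\la\ell_j-\ell_{j+1},e_j-e_{j+1}\ra .
\]
For a sufficiently fine subdivision we therefore have $\sum_j(4-\|\ell_j+\ell_{j+1}\|^2)<1$.

On the rescaled spaces converging to $\Y$, choose $1$-Lipschitz functions $b_j^n\to\ell_j\circ\pi$ with $b_m^n=-b_0^n$. At a.e.\ point of $\X_1$, the differentials $db_j^n$ can be regarded as numbers in $[-1,1]$. The first and the last are opposite, so two consecutive ones have non-positive product. Thus $\sum_j(4-|db_j^n+db_{j+1}^n|^2)$ is at least $3$ on $\X_1$, and it is non-negative everywhere. By (F5), its mean on the unit ball has upper limit less than $1$. This contradicts the choice of $x$ as a density point, and the claim follows from Lemma \ref{lem:maximal}.
\end{proof}

Theorem \ref{thm:main} is a special case of the following statement, by the Bishop--Gromov inequality.

\begin{theorem}\label{thm:general}
Let $(\X,\di,\m)$ be a $\cd(K,N)$ space, $N<\infty$.
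\begin{enumerate}
\item[(i)] If $\m$ has growth order $3$ at a.e.\ point, then $\X$ is rectifiable.
\item[(ii)] At a.e.\ point where $\m$ has growth order $4$, some tangent is a normed space with a multiple of the Lebesgue measure.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) The set $\X_0$ is null, because distance functions have slope $1$. For $k=1$ use Theorem \ref{thm:gap}(ii). For $k\ge2$ we have $3\le k+1$, and we use Theorem \ref{thm:gap}(i).

(ii) Let $x$ be a generic density point of a set on which \eqref{eq:growth} holds with $s=4$ and a fixed constant. Every point of a tangent at $x$ is a limit of points of this set. Hence every tangent at $x$ has growth order $4$ everywhere. Let $\Y$ be the horizontal tangent given by Lemma \ref{lem:maximal}. If $n(x)\le2$, then $\Y$ is a normed space by Theorem \ref{thm:rigidity}. If $n(x)\ge3$, then $4\le n(x)+1$, so $\Y$ is rectifiable by Theorem \ref{thm:gap}(i). In that case $\Y$ has a normed tangent, which is a tangent at $x$ by (F4).
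\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ahlfors}]
By \eqref{eq:densities}, the measure has growth order $s$ at a.e.\ $x$. In every tangent at such a point, the ball of radius $r$ around the base point has measure comparable to $r^s$ for all $r>0$. By Theorem \ref{thm:general}(ii), one of these tangents is a normed space with a multiple of the Lebesgue measure. So $s$ is an integer, and $s\le3$. By Theorem \ref{thm:general}(i), $\X$ is rectifiable, and its tangents have dimension $s$.
\end{proof}

\begin{remark}\label{rmk:open}
The restrictions on the dimension enter in two places. First, Theorem \ref{thm:rigidity} uses Lemma \ref{lem:round}, whose proof is planar. Theorem \ref{thm:rigidity} for all normed spaces $V$ would give Theorem \ref{thm:main}(ii) for every $N$. Second, for $k\ge2$ we know that $n(x)=k$ a.e.\ on $\X_k$ only under the growth assumption of Theorem \ref{thm:gap}(i). By Corollary \ref{cor:criterion}, these two statements in full generality would imply the rectifiability of all $\cd(K,N)$ spaces.
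\end{remark}

\end{document}
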